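\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A Dissipation Approach to Lipschitz Extension]{A Dissipation Approach to Lipschitz Extension into Finite-Dimensional Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Lipschitz map from a subset of $L_p$, $1\le p\le 2$, into $n$-dimensional Euclidean space extends to all of $L_p$ with a loss of $O(n^{1/p-1/2})$ in the Lipschitz constant. The bound is optimal and answers a 1984 problem of Johnson and Lindenstrauss. We also prove Kalton's conjecture that, for $\alpha$-H\"older maps from subsets of arbitrary metric spaces, $1/2\le\alpha\le1$, the loss is $O(n^{\alpha-1/2})$. Both results are cases of one extension theorem for uniformly smooth domains and finite-dimensional uniformly convex targets. The extension is an averaged gradient of the optimal value of a network design problem, in which conductances are traded against dissipated power.
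\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A basic task in metric geometry is to extend a map from a subset of a space to the whole space while keeping its Lipschitz or H\"older constant under control. Let $X$ be a metric space, $Z$ a normed space and $0<\alpha\le1$. Denote by $e^\alpha(X,Z)$ the infimum of the numbers $K$ with the following property: whenever $T\subseteq X$ and $f:T\to Z$ satisfies $\norm{f(s)-f(t)}\le d(s,t)^\alpha$ for all $s,t\in T$, there is $F:X\to Z$ such that
\begin{equation*}
F|_T=f,\qquad \norm{F(x)-F(x')}\le K\,d(x,x')^\alpha\quad\text{for all }x,x'\in X. \tag{EXT}
\end{equation*}
We write $e(X,Z)$ when $\alpha=1$.

Extending one coordinate at a time shows that $e(X,\ell_2^n)\le\sqrt n$ for every $X$, while Kirszbraun's theorem \cite{Kirszbraun} gives $e(L_2,\ell_2^n)=1$. Johnson and Lindenstrauss \cite[Problem~1]{JL} asked whether the spaces $L_p$ interpolate between these two bounds:
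\begin{equation}
\label{eq:JL}
e(L_p,\ell_2^n)\le C(p)\,n^{1/p-1/2},\qquad 1<p<2 .
\end{equation}
Similarly, Minty \cite{Minty} proved that $e^{1/2}(X,\ell_2^n)=1$ for every $X$, and Kalton \cite[Problem~11.3]{Kalton} conjectured that
\begin{equation}
\label{eq:Kalton}
e^\alpha(X,\ell_2^n)\le C\,n^{\alpha-1/2},\qquad 1/2\le\alpha\le1 .
\end{equation}
Both problems are discussed at length, as longstanding open questions, by Naor and Rabani \cite[Sections~1.1--1.2]{NR}.

This work proves \eqref{eq:JL} and \eqref{eq:Kalton}, with universal constants. More generally, let $X$ be a $p$-uniformly smooth Banach space and $Z$ an $n$-dimensional $q$-uniformly convex space, where $1\le p\le2\le q<\infty$. We show (Theorem~\ref{thm:main}) that
\begin{equation}
\label{eq:main}
e^\alpha(X,Z)\le K\,n^{\max\{\alpha/p-1/q,\,0\}},
\end{equation}
where $K$ depends only on $q$ and on the smoothness and convexity constants. The case $p=1$ places no restriction on $X$.

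Our construction resembles the \emph{dissipation potential} used by Bonifaci \cite{Bonifaci} for $\ell_1$-minimization. In that work the nonsmooth cost of a current $\varphi$ is written as
\[
|\varphi|=\inf_{c>0}\tfrac12\left(c+\varphi^2/c\right),
\]
the price of a conductance $c$ plus the power it dissipates, and the conductances become the variables of a differentiable problem. A cost of the same kind occurs in (EXT). For $y\in Z^*$, the classical extension of the scalar function $\ip{y}{f}$ is $\sup_{s\in T}[\ip{y}{f(s)}-\norm{y}\norm{x-s}]$: a current $y$ is carried from $x$ to $T$, at a cost equal to its size times the distance. We replace this cost by a dissipation potential and optimize over tree networks joining $x$ to $T$. The optimal value $W(x,y)$ turns out to be smooth \emph{jointly} in $x$ and $y$. The map $F(x)$ is then the average of $\nabla_yW(x,y)$ over a ball, and the dimension enters only through the length of a typical chord of that ball.

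The paper is structured as follows. Section~\ref{sec:network} introduces the network design problem and bounds the second differences of its value. In Section~\ref{sec:average} we turn the value into a Lipschitz approximation of $f$ at one scale. Section~\ref{sec:extension} combines the scales and derives \eqref{eq:JL}--\eqref{eq:main}. Section~\ref{sec:l1} treats the target $\ell_1^n$, which is not uniformly convex.

\emph{Related literature.}
For linear operators, the estimate $n^{1/p-1/q}$ is a theorem of K\"onig, Retherford and Tomczak-Jaegermann \cite{KRT}, under type and cotype assumptions. For Lipschitz maps from an $N$-point subset of $L_p$ into Hilbert space, Marcus and Pisier \cite{MP} obtained the loss $C(p)(\log N)^{1/p-1/2}$. Their bound motivated \eqref{eq:JL}, which implies it. The cases $\alpha\le p/q$ of \eqref{eq:main}, where the dimension plays no role, are known from the work of Ball \cite{Ball} and of Naor, Peres, Schramm and Sheffield \cite{NPSS}. In the interior of the ranges of \eqref{eq:JL} and \eqref{eq:Kalton} we know of no earlier upper bound with the conjectured exponent.

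Naor and Rabani \cite[Section~1.2]{NR} proposed a nonlinear version of \cite{KRT} for all metric spaces of Markov type $p$. They listed as its consequences \eqref{eq:JL}, \eqref{eq:Kalton} and the corresponding bounds for maps from $\ell_p$ to $\ell_q^n$. We prove these consequences, but not the statement for general metric spaces of Markov type $p$. Ball's problem, asking whether $e(\ell_2,\ell_1)$ is finite, was recently solved in \cite{Naor26,OpenAI}; Section~\ref{sec:l1} gives the corresponding bound for $p<2$.

Several of our tools have precedents. The variational formula for $|\varphi|$ is classical \cite{Bach}. Azagra, Le Gruyer and Mudarra \cite{ALM} derive Kirszbraun's theorem by differentiating a $C^{1,1}$ function on a product of Hilbert spaces. Obtaining two-sided smoothness from an envelope goes back to Lasry and Lions \cite{LL}, and optimizing over martingales is in the spirit of Pisier's renorming theorem \cite{Pisier}. Averaging a gradient over a ball is the construction of the Steiner point, see \cite[Chapter~3]{BL}, and the passage from one scale to all scales is a Whitney-type argument, as in \cite{JLS}. Our contribution is the value function $W$, together with the observation that joint smoothness improves the factor $\sqrt n$ of the Steiner point to $n^{1/p-1/2}$.

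\emph{Notation.}
All spaces are real. The dual of the target is $Y=Z^*$, and the gradient of a function on $Y$ is regarded as an element of $Z$. Random vectors take finitely many values, unless a density is specified. Throughout, $1\le p\le 2\le q<\infty$ and
\[
r=\frac{q}{q-1}\in(1,2],\qquad \gamma=\frac1p-\frac1q=\frac1p+\frac1r-1 .
\]
Note that $0\le r\gamma\le1$. The letter $C$ denotes a universal constant.

\begin{table}[ht]
\begin{center}
\begin{tabular}{l|l|l|l}
\textbf{Quantity} & \textbf{General bound} & \textbf{This paper} & \textbf{Reference}\\
\hline
$e(L_p,\ell_2^n)$, $1\le p\le2$ & $\sqrt n$ & $\Theta(n^{1/p-1/2})$ & Corollary~\ref{cor:JL}\\
$e^\alpha(X,\ell_2^n)$, $1/2\le\alpha\le1$ & $\sqrt n$ & $O(n^{\alpha-1/2})$ & Corollary~\ref{cor:Kalton}\\
$e(L_p,\ell_1^n)$, $1\le p\le2$ & $\sqrt n$ & $O(n^{1/p-1/2})$ & Theorem~\ref{thm:l1}
\end{tabular}
\bigskip
\caption{Extension constants for $n$-dimensional targets}
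\end{center}
\end{table}

\section{Lipschitz extension and the network design problem}
\label{sec:network}

\subsection{Assumptions on the extension problem}

We use uniform smoothness in the following form.

\begin{definition}
Let $1\le p\le2$ and $S\ge1$. A normed space is \emph{$(p,S)$-smooth} if
\begin{equation}
\label{eq:smooth}
\E\norm{x+\xi}^p\le\norm{x}^p+S\,\E\norm{\xi}^p
\end{equation}
for every vector $x$ and every random vector $\xi$ with $\E\xi=0$.
\end{definition}

For $p>1$ this is equivalent, up to the value of the constant, to having a modulus of smoothness of power type $p$. The dual of $Z$ has this property with exponent $r$ exactly when $Z$ has a modulus of convexity of power type $q$; see \cite{Pisier,BCL}.

\begin{proposition}
\label{prop:examples}
Every normed space is $(1,1)$-smooth. The space $L_p$ is $(p,2)$-smooth for $1\le p\le2$, and $L_u$ is $(2,u-1)$-smooth for $2\le u<\infty$.
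\end{proposition}
\begin{proof}
The first claim is the triangle inequality. For $1<p\le2$, the derivative of $\psi(a)=|a|^p$ satisfies $|\psi'(a)-\psi'(b)|\le2p|a-b|^{p-1}$, so that $\psi(a+b)\le\psi(a)+\psi'(a)b+2|b|^p$. Taking expectations and integrating gives the second claim. The third follows in the same way from the standard bound $\frac{d^2}{dt^2}\norm{x+th}_u^2\le2(u-1)\norm{h}_u^2$; see \cite{Pinelis}.
\end{proof}

In this section and the next, $T\subseteq X$ is nonempty, $f:T\to Z$, and we assume:
\begin{enumerate}
\item[(A.1)] $X$ is a $(p,S)$-smooth Banach space;
\item[(A.2)] $\dim Z=n$, and $Y=Z^*$ is $(r,S)$-smooth;
\item[(A.3)] $\norm{f(s)-f(t)}\le1+\norm{s-t}$ for all $s,t\in T$.
\end{enumerate}
Assumption (A.3) fixes a unit of length. It holds for every $\alpha$-H\"older map with constant $1$.

\subsection{The dissipation potential}

\begin{definition}
A \emph{tree at $x\in X$} is a pair $(M,s)$ defined on a finite filtered probability space, where $M=(M_0,\dots,M_m)$ is an $X$-valued martingale with $M_0=x$, and $s$ is a random element of $T$. Its \emph{cost} is
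\[
\ell(M,s)=\sum_{i=1}^m\E\norm{M_i-M_{i-1}}^p+\E\norm{s-M_m}^p .
\]
For $y\in Y$ with $\norm y\le3$, a \emph{network at $(x,y)$} is a tree at $x$ together with a random vector $\eta\in Y$, defined on the same probability space, such that $\E\eta=y$ and $\norm\eta\le8$.
\end{definition}

\begin{definition}
Let $A=8S$ and $B=73S$. The \emph{dissipation potential} of a network is
\[
\mathcal D(M,s,\eta)=A\,\ell(M,s)+B\,\E\norm\eta^r ,
\]
and its \emph{value} is $\E\ip{\eta}{f(s)}-\mathcal D(M,s,\eta)$. The \emph{network design problem} is
\begin{equation*}
W(x,y)=\sup\bigl\{\E\ip{\eta}{f(s)}-\mathcal D(M,s,\eta)\ :\ (M,s,\eta)\text{ is a network at }(x,y)\bigr\}. \tag{ND}
\end{equation*}
\end{definition}

\begin{remark}
The atoms of the filtration form a rooted tree drawn in $X$, with root $x$ and with leaves wired to points of $T$. Let the conductance $c_e$ of an edge be the probability of traversing it. Then $\ell=\sum_ec_e\,(\text{length of }e)^p$ is a linear charge on the conductances. The current $y$ injected at the root reaches $T$ in portions $\varphi_e=c_e\eta_e$. For $r=2$, the term $\E\norm\eta^2=\sum\norm{\varphi_e}^2/c_e$ is the power dissipated in the last edges. Thus $\mathcal D$ has the same two terms as the potential of \cite{Bonifaci}. Here the currents are vectors, and the shape of the network is also free.
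\end{remark}

\subsection{Basic properties of the optimal value}

We first show that a cheap tree only reaches values of $f$ close to those near its root.

\begin{lemma}
\label{lem:spread}
For every tree $(M,s)$ at $x$ and every $t\in T$,
\[
\E\norm{f(s)-f(t)}\le3+\norm{x-t}+S\,\ell(M,s).
\]
\end{lemma}
\begin{proof}
Applying \eqref{eq:smooth} conditionally at each step gives $\E\norm{M_m-x}^p\le S\sum_i\E\norm{M_i-M_{i-1}}^p$. Since $u\le1+u^p$ for $u\ge0$,
\[
\E\norm{s-x}\le\E\norm{s-M_m}+\E\norm{M_m-x}\le2+S\,\ell(M,s).
\]
The claim now follows from (A.3).
\end{proof}

\begin{lemma}
\label{lem:value}
The function $W$ is finite. If $t\in T$, $\norm{x-t}\le2$ and $\norm y\le2$, then
\begin{equation}
\label{eq:value}
|W(x,y)-\ip{y}{f(t)}|\le324S,
\end{equation}
and every network at $(x,y)$ of value at least $W(x,y)-1$ satisfies $\PP(\norm\eta\le6)\ge1/2$.
\end{lemma}
\begin{proof}
For any $t\in T$ we have $\E\ip{\eta}{f(s)}\le\ip{y}{f(t)}+8\,\E\norm{f(s)-f(t)}$. By Lemma~\ref{lem:spread} and the choice $A=8S$, the value of a network is therefore at most
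\begin{equation}
\label{eq:upper}
\ip{y}{f(t)}+8(3+\norm{x-t})-B\,\E\norm\eta^r .
\end{equation}
The network with $m=0$, $s=t$ and $\eta=y$ shows that
\begin{equation}
\label{eq:lower}
W(x,y)\ge\ip{y}{f(t)}-A\norm{x-t}^p-B\norm y^r .
\end{equation}
These two bounds give finiteness. They also give \eqref{eq:value}, because $4A+4B=324S$.

For a network of value at least $W(x,y)-1$, comparing \eqref{eq:upper} with \eqref{eq:lower} yields
\[
B\,\E\norm\eta^r\le41+32S+B\,2^r\le B(1+2^r).
\]
By Markov's inequality, $\PP(\norm\eta>6)\le(1+2^r)/6^r\le1/2$.
\end{proof}

\subsection{Bounds on second differences}

Networks can be joined at a common root, and they can be translated. Each operation bounds the second differences of $W$ from one side. In this subsection $(\xi,\kappa)$ is a random vector in $X\times Y$ with mean zero; its two components need not be independent.

\begin{lemma}
\label{lem:join}
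If $\norm{y+\kappa}\le3$ always, then
\[
\E W(x+\xi,y+\kappa)\le W(x,y)+A\,\E\norm\xi^p .
\]
In particular, $W(x,\cdot)$ is concave.
\end{lemma}
\begin{proof}
For each value $(h,k)$ of $(\xi,\kappa)$ choose a network at $(x+h,y+k)$. By adding constant steps, we may assume that their martingales have the same length. Define a new network whose first step reveals $(\xi,\kappa)$ and moves from $x$ to $x+\xi$, and which then follows the network chosen for $(\xi,\kappa)$. Since $(\xi,\kappa)$ has mean zero, this is a network at $(x,y)$. Its value is the mean value of the chosen networks minus $A\,\E\norm\xi^p$. Taking suprema proves the inequality, and $\xi=0$ gives concavity.
\end{proof}

\begin{lemma}
\label{lem:translate}
If $\dist(x,T)<2$, $\norm y\le2$ and $\norm\kappa\le1$ always, then
\[
W(x,y)\le\E W(x+\xi,y+\kappa)+AS\,\E\norm\xi^p+2BS\,\E\norm\kappa^r .
\]
\end{lemma}
\begin{proof}
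Let $(M,s,\eta)$ be a network at $(x,y)$ of value $v\ge W(x,y)-1$, and put
\[
w=\one_{\{\norm\eta\le6\}}/\PP(\norm\eta\le6).
\]
By Lemma~\ref{lem:value}, $0\le w\le2$. Since $\E w=1$, we also have $\E w^r\le2$. For fixed $h\in X$ and $k\in Y$ with $\norm k\le1$, the triple $(M+h,s,\eta+wk)$ is a network at $(x+h,y+k)$: the new current has mean $y+k$ and norm at most $8$.

Now substitute $(\xi,\kappa)$, drawn independently of the network, for $(h,k)$, and average the resulting values. The increments of the martingale are unchanged. The term $\E\ip{\eta}{f(s)}$ is unchanged on average, since $\E\kappa=0$. For the other two terms, (A.1) and (A.2) give
\begin{align*}
\E\norm{s-M_m-\xi}^p&\le\E\norm{s-M_m}^p+S\,\E\norm\xi^p,\\
\E\norm{\eta+w\kappa}^r&\le\E\norm\eta^r+2S\,\E\norm\kappa^r .
\end{align*}
Hence $\E W(x+\xi,y+\kappa)\ge v-AS\,\E\norm\xi^p-2BS\,\E\norm\kappa^r$. Let $v$ tend to $W(x,y)$.
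\end{proof}

We record the three properties of $W$ that will be used from now on.

\begin{definition}
A real function $W$ on $X\times\{y\in Y:\norm y\le3\}$ is a \emph{$\Lambda$-regular value function} for $f$ if:
\begin{enumerate}
\item[(P.1)] $W(x,\cdot)$ is concave for every $x$;
\item[(P.2)] $|W(x,y)-\ip{y}{f(t)}|\le\Lambda$ whenever $t\in T$, $\norm{x-t}\le2$ and $\norm y\le2$;
\item[(P.3)] whenever $\dist(x,T)<2$, $\norm y\le2$, and $(\xi,\kappa)$ has mean zero with $\norm\kappa\le1$,
\[
|\E W(x+\xi,y+\kappa)-W(x,y)|\le\Lambda\,\E\bigl(\norm\xi^p+\norm\kappa^r\bigr).
\]
\end{enumerate}
\end{definition}

\begin{corollary}
\label{cor:regular}
The optimal value of \textup{(ND)} is a $324S^2$-regular value function for $f$.
\end{corollary}
\begin{proof}
This is the content of Lemmas~\ref{lem:value}, \ref{lem:join} and \ref{lem:translate}.
\end{proof}

\section{From the optimal value to a Lipschitz map}
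\label{sec:average}

In this section $W$ is any $\Lambda$-regular value function for $f$. Assumption (A.2) is used only in Lemma~\ref{lem:ball}.

\subsection{Mixed differences}

For $h\in X$ and $k\in Y$, let
\[
\Delta_h\Delta_kW(x,y)=W(x+h,y+k)-W(x+h,y)-W(x,y+k)+W(x,y).
\]
Property (P.3) bounds this quantity by a multiple of $\norm h^p+\norm k^r$. When one of these two terms is much smaller than the other, a better bound is obtained by lengthening the corresponding increment until they are equal.

\begin{lemma}
\label{lem:mixed}
Let $\dist(x,T)<1$, $\norm y\le1$ and $0<\norm h,\norm k\le1$. Then
\[
|\Delta_h\Delta_kW(x,y)|\le8\Lambda\,\norm h\norm k\,\bigl(\max\{\norm h^p,\norm k^r\}\bigr)^{-\gamma}.
\]
\end{lemma}
\begin{proof}
Let $\varepsilon=\max\{\norm h^p,\norm k^r\}\le1$. Write $h=aH$ and $k=bK$, where $\norm H^p=\norm K^r=\varepsilon$ and $a,b\in(0,1]$. At least one of $a,b$ equals $1$. For $u,v\in[0,1]$ put
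\[
g(u,v)=W(x+uH,y+vK),\qquad D(u,v)=g(u,v)-g(u,0)-g(0,v)+g(0,0).
\]
Property (P.3) is available at each of the points $(x+uH,y+vK)$.

Apply it at $u=v=1/2$, first with $(\xi,\kappa)=\pm(H,K)/2$ and then with $(\xi,\kappa)=\pm(H,-K)/2$. This shows that both $g(1,1)+g(0,0)$ and $g(1,0)+g(0,1)$ are within $2\Lambda\varepsilon$ of $2g(1/2,1/2)$. Therefore $|D(1,1)|\le4\Lambda\varepsilon$.

Suppose that $b=1$. Apply (P.3) at $(a,v)$ with $\kappa=0$, and with $\xi$ equal to $(1-a)H$ with probability $a$ and to $-aH$ otherwise. We get
\[
|a\,g(1,v)+(1-a)\,g(0,v)-g(a,v)|\le\Lambda\varepsilon\bigl(a(1-a)^p+(1-a)a^p\bigr)\le2a\Lambda\varepsilon .
\]
Using this for $v=0$ and $v=1$ gives $|D(a,1)-aD(1,1)|\le4a\Lambda\varepsilon$, and so $|D(a,1)|\le8a\Lambda\varepsilon$. If instead $a=1$, the same argument in the second variable gives $|D(1,b)|\le8b\Lambda\varepsilon$. In both cases
\[
|D(a,b)|\le8\Lambda\,ab\,\varepsilon=8\Lambda\norm h\norm k\,\varepsilon^{1-1/p-1/r}. \qedhere
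\]
\end{proof}

\subsection{Averaging the gradient}

Let $\rho$ be a probability density on $Y$ that vanishes outside the ball of radius $1/2$ and whose superlevel sets $\{\rho>u\}$, $u>0$, are convex. Let $(y,u)$ be uniformly distributed in $\{(y,u):0<u<\rho(y)\}$, so that $y$ has density $\rho$. For a unit vector $k\in Y$, denote by $\tau_k\le1$ the length, in the norm of $Y$, of the chord of $\{\rho>u\}$ that passes through $y$ in direction $k$.

\begin{definition}
Such a density $\rho$ has \emph{sensitivity at most $\lambda$} if $\E[1/\tau_k]\le\lambda$ for every unit vector $k\in Y$.
\end{definition}

\begin{lemma}
\label{lem:ball}
Under \textup{(A.2)}, the uniform density on the ball of radius $1/2$ in $Y$ has sensitivity at most $q\,(4Sn)^{1/r}$.
\end{lemma}
\begin{proof}
Let $U=1-2\norm y$, and let $t\ge0$ satisfy $t^r=U/(4S)$. By \eqref{eq:smooth},
\[
\min_\pm\norm{y\pm tk}^r\le\norm y^r+U/4\le2^{-r}(1-U)+2^{-r}U=2^{-r}.
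\]
So one of the points $y\pm tk$ lies in the ball, and $\tau_k\ge(U/4S)^{1/r}$. Moreover, $\PP(U\le v)=1-(1-v)^n\le nv$ for $v\in[0,1]$. Thus $U$ stochastically dominates the uniform distribution on $[0,1/n]$, and
\[
\E\,U^{-1/r}\le\int_0^{1/n}n\,v^{-1/r}\,dv=q\,n^{1/r}. \qedhere
\]
\end{proof}

By (P.1), the function $W(x,\cdot)$ is Lipschitz on the unit ball of $Y$, and hence differentiable almost everywhere there. We can therefore define the \emph{map induced by $W$ and $\rho$},
\begin{equation}
\label{eq:F}
F(x)=\int_Y\nabla_yW(x,y)\,\rho(y)\,dy\ \in Z .
\end{equation}

\begin{theorem}
\label{thm:scale}
If $\rho$ has sensitivity at most $\lambda$, the map \eqref{eq:F} satisfies
\begin{align}
\norm{F(x)-f(t)}&\le2\Lambda &&\text{if }t\in T,\ \norm{x-t}\le2,\label{eq:close}\\
\norm{F(x+h)-F(x)}&\le8\Lambda\min\bigl\{\norm h^{p/q},\ \lambda^{r\gamma}\norm h\bigr\}&&\text{if }\dist(x,T)<1,\ \norm h\le1.\label{eq:modulus}
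\end{align}
\end{theorem}
\begin{proof}
For \eqref{eq:close}, note that $\omega(y)=W(x,y)-\ip{y}{f(t)}$ is concave, and $|\omega|\le\Lambda$ on the ball of radius $2$. At a point of differentiability with $\norm y\le1/2$, every unit vector $k$ satisfies
\[
\ip{k}{\nabla\omega(y)}\ge\omega(y+k)-\omega(y)\ge-2\Lambda .
\]
Hence $\norm{\nabla_yW(x,y)-f(t)}\le2\Lambda$, and it remains to average over $y$.

For \eqref{eq:modulus}, let $h\ne0$, fix a unit vector $k\in Y$, and put $G(y)=W(x+h,y)-W(x,y)$. Write the random chord in the definition of $\tau_k$ as $[y_0,y_0+\tau_kk]$. Conditionally on $u$ and on the line $y+\R k$, the point $y$ is uniform on this chord. Integrating the derivative of $G$ along the chord gives
\[
\ip{k}{F(x+h)-F(x)}=\E\,\partial_kG(y)=\E\,\frac{G(y_0+\tau_kk)-G(y_0)}{\tau_k}=\E\,\frac{\Delta_h\Delta_{\tau_kk}W(x,y_0)}{\tau_k}.
\]
By Lemma~\ref{lem:mixed}, the absolute value of the right-hand side is at most
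\[
8\Lambda\norm h\,\E\min\{\norm h^{-p\gamma},\tau_k^{-r\gamma}\}.
\]
We have $1-p\gamma=p/q$. Since $0\le r\gamma\le1$, Jensen's inequality gives $\E\,\tau_k^{-r\gamma}\le\lambda^{r\gamma}$. Taking the supremum over $k$ completes the proof.
\end{proof}

\begin{remark}
For $Z=\ell_2^n$ a typical chord has length of order $n^{-1/2}$. If we only knew that $|G|=O(\norm h)$, the last proof would give the Lipschitz constant $O(\sqrt n)$. By Lemma~\ref{lem:mixed}, the values of $G$ at the two ends of such a chord differ by only $O(n^{1/p-1}\norm h)$. This accounts for the exponent $1/p-1/2$.
\end{remark}

\section{Extension theorems}
\label{sec:extension}

\subsection{Combining the scales}

Theorem~\ref{thm:scale} approximates $f$ up to a bounded error in a unit neighborhood of $T$. To obtain an extension, we use at each point the approximations whose scale is comparable to the distance from $T$.

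\begin{lemma}
\label{lem:glue}
Let $X,Z$ be Banach spaces, $0<\alpha\le1$ and $K\ge1$. Suppose that for every nonempty $T\subseteq X$ and every $f:T\to Z$ satisfying \textup{(A.3)} there is $F:X\to Z$ such that
\begin{align*}
\norm{F(x)-f(t)}&\le K&&\text{if }t\in T,\ \norm{x-t}\le2,\\
\norm{F(x)-F(x')}&\le K\norm{x-x'}^\alpha&&\text{if }\dist(x,T)<1,\ \norm{x-x'}\le1 .
\end{align*}
Then $e^\alpha(X,Z)\le100K$.
\end{lemma}
\begin{proof}
Let $f:T\to Z$ be $\alpha$-H\"older with constant $1$. By continuity we may assume that $T$ is closed. Write $\delta(x)=\dist(x,T)$. For $j\in\mathbb Z$, the map $s\mapsto2^{-j\alpha}f(2^js)$ on $2^{-j}T$ satisfies (A.3). Applying the hypothesis and scaling back, we obtain maps $F_j$ with
\begin{align}
\norm{F_j(x)-f(t)}&\le K2^{j\alpha}&&\text{if }t\in T,\ \norm{x-t}\le2^{j+1},\label{eq:Fj1}\\
\norm{F_j(x)-F_j(x')}&\le K\norm{x-x'}^\alpha&&\text{if }\delta(x)<2^j,\ \norm{x-x'}\le2^j.\label{eq:Fj2}
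\end{align}
For $x\notin T$ let $\chi_j(x)=\max\{0,\,1-|\log_2\delta(x)+2-j|\}$. These numbers sum to $1$, at most two of them are nonzero, and $\chi_j(x)\ne0$ only if $2\delta(x)<2^j<8\delta(x)$. Define $\bar F=f$ on $T$ and $\bar F=\sum_j\chi_jF_j$ outside $T$. For each $x$ choose $t(x)\in T$ with $\norm{x-t(x)}\le2\delta(x)$. By \eqref{eq:Fj1},
\begin{equation}
\label{eq:near}
\norm{\bar F(x)-f(t(x))}\le8K\delta(x)^\alpha .
\end{equation}

Consider distinct points $x,x'$ with $\delta(x')\le\delta(x)$, and let $d=\norm{x-x'}$. If $d\ge\delta(x)/2$, then $\norm{t(x)-t(x')}\le9d$, and \eqref{eq:near} gives $\norm{\bar F(x)-\bar F(x')}\le(32K+9)d^\alpha$.

If $d<\delta(x)/2$, then $\delta(x')>\delta(x)/2$. At most four indices $j$ have $\chi_j(x)\neq0$ or $\chi_j(x')\ne0$. Each of them satisfies $\delta(x)<2^j<8\delta(x)$ and $|\chi_j(x)-\chi_j(x')|\le3d/\delta(x)$. We write
\[
\bar F(x)-\bar F(x')=\sum_j\chi_j(x')\bigl(F_j(x)-F_j(x')\bigr)+\sum_j\bigl(\chi_j(x)-\chi_j(x')\bigr)\bigl(F_j(x)-f(t(x))\bigr).
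\]
By \eqref{eq:Fj2}, the first sum has norm at most $Kd^\alpha$. By \eqref{eq:Fj1}, the second has norm at most $96K\,d\,\delta(x)^{\alpha-1}\le96Kd^\alpha$.
\end{proof}

\begin{theorem}
\label{thm:main}
Let $1\le p\le2\le q<\infty$, $0<\alpha\le1$ and $S\ge1$. Let $X$ be a $(p,S)$-smooth Banach space, and let $Z$ be an $n$-dimensional normed space whose dual is $(q/(q-1),S)$-smooth. Then
\[
e^\alpha(X,Z)\le C\,q\,S^3\,n^{\max\{\alpha/p-1/q,\,0\}} .
\]
\end{theorem}
\begin{proof}
We first check that for $0<d\le1$,
\begin{equation}
\label{eq:interp}
\min\{d^{p/q},\,n^\gamma d\}\le n^{\max\{\alpha/p-1/q,\,0\}}\,d^\alpha .
\end{equation}
This is clear if $\alpha\le p/q$, so let $\alpha>p/q$. If $d\le n^{-1/p}$, then $n^\gamma d^{1-\alpha}\le n^{\alpha/p-1/q}$. If $d\ge n^{-1/p}$, then $d^{p/q-\alpha}\le n^{\alpha/p-1/q}$.

Given $f$ satisfying (A.3), apply Theorem~\ref{thm:scale} with the value function of Corollary~\ref{cor:regular} and the density of Lemma~\ref{lem:ball}. Here $\Lambda=324S^2$ and $\lambda^{r\gamma}\le4qSn^\gamma$. By \eqref{eq:interp}, the hypothesis of Lemma~\ref{lem:glue} holds with $K=32\,qS\Lambda\,n^{\max\{\alpha/p-1/q,\,0\}}$.
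\end{proof}

\subsection{The problems of Johnson--Lindenstrauss and Kalton}

\begin{corollary}
\label{cor:JL}
For all $1\le p\le2$ and $n\ge1$,
\[
C^{-1}n^{1/p-1/2}\le e(\ell_p,\ell_2^n)\le e(L_p,\ell_2^n)\le C\,n^{1/p-1/2}.
\]
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:examples}, the upper bound is Theorem~\ref{thm:main} with $q=S=2$ and $\alpha=1$. The middle inequality holds because $\ell_p$ embeds isometrically in $L_p$.

The lower bound is classical, and we recall the argument. By Kashin's theorem \cite{Kashin}, there are a universal $c>0$ and an $n$-dimensional subspace $E\subseteq\R^{2n}$ on which $\norm v_1\ge2c\sqrt n\norm v_2$. Let $\mu=c\,n^{1/p-1/2}$. H\"older's inequality gives $\norm v_p\ge\mu\norm v_2$ on $E$. Thus $v\mapsto\mu v$ is $1$-Lipschitz from $E\subseteq\ell_p^{2n}$ to the Euclidean space $(E,\norm\cdot_2)$. By a theorem of Lindenstrauss \cite[Chapter~7]{BL}, if a linear map from a subspace to a finite-dimensional space has a $K$-Lipschitz extension, then it has a linear extension $V$ of norm at most $K$. Regarding $V$ as an operator on $\R^{2n}$ with range $E$, and writing $e_i$ for the standard basis, we get
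\[
\mu n=\operatorname{tr}V\le\sum_{i=1}^{2n}\norm{Ve_i}_2\le2nK. \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:Kalton}
For every metric space $X$, all $1/2\le\alpha\le1$ and all $n\ge1$,
\[
e^\alpha(X,\ell_2^n)\le C\,n^{\alpha-1/2}.
\]
\end{corollary}
\begin{proof}
Embed $X$ isometrically in a Banach space and apply Theorem~\ref{thm:main} with $p=S=1$ and $q=2$.
\end{proof}

The reduction of \cite{JL} now extends the Marcus--Pisier bound from $L_p$ to all $p$-smooth spaces and to H\"older maps.

\begin{corollary}
Let $X$ be a $(p,S)$-smooth Banach space and $p/2\le\alpha\le1$. Every $\alpha$-H\"older map from an $N$-point subset of $X$, $N\ge2$, into a Hilbert space extends to $X$ with a loss of at most $CS^3(\log N)^{\alpha/p-1/2}$.
\end{corollary}
\begin{proof}
Let $f$ be the map. By the Johnson--Lindenstrauss lemma, its image admits an embedding $g$ into $\ell_2^n$, with $n\le C\log N$, that has distortion at most $2$. Extend $g\circ f$ by Theorem~\ref{thm:main}, extend $g^{-1}$ by Kirszbraun's theorem, and compose the two extensions.
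\end{proof}

\section{Extension into \texorpdfstring{$\ell_1^n$}{l1}}
\label{sec:l1}

Let $Z=\ell_1^n$, so that $Y=\ell_\infty^n$, and set $q=r=2$. We keep (A.1) and (A.3). Assumption (A.2) no longer holds with a constant independent of $n$. We compensate by charging for each coordinate of the current in proportion to the spread of the corresponding coordinate of $f(s)$. As far as we know, the device of flattening cut probabilities by a cubic polynomial is also the one used in \cite{OpenAI}, and we claim no novelty for it.

For $u\in[0,1]$ and $|v|\le3$, let $\beta(u)=u(1-u)$ and
\[
\Psi(u,v)=v(3u^2-2u^3)-v^2\beta(u)^2+100\,\beta(u).
\]
For a random vector $\zeta\in\ell_1^n$ and $\norm y_\infty\le3$, define
\[
\Gamma(\zeta,y)=\sum_{i=1}^n\int_\R\Bigl(\Psi\bigl(\PP(\zeta_i>\theta),y_i\bigr)-y_i\one_{\{\theta<0\}}\Bigr)\,d\theta .
\]
The integrands have bounded support, because $\Psi(0,v)=0$ and $\Psi(1,v)=v$.

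\begin{lemma}
\label{lem:Gamma}
The quantity $\Gamma(\zeta,y)$ is jointly concave in the law of $\zeta$ and in $y$. For every $z\in\ell_1^n$, and every $\kappa$ with mean zero and $\norm{y+\kappa}_\infty\le3$,
\begin{align}
|\Gamma(\zeta,y)-\ip yz|&\le107\,\E\norm{\zeta-z}_1,\label{eq:G1}\\
\Gamma(\zeta,y)-\E_\kappa\Gamma(\zeta,y+\kappa)&\le\E\norm\kappa_\infty^2\cdot\E\norm{\zeta-z}_1.\label{eq:G2}
\end{align}
\end{lemma}
\begin{proof}
Using $|\beta'|\le1$, $\beta\le1/4$ and $|v|\le3$, we compute
\begin{gather*}
\Psi_{vv}=-2\beta^2,\qquad|\Psi_{uv}|=|6\beta-4v\beta\beta'|\le18\beta,\\
\Psi_{uu}=6v\beta'-v^2(2\beta'^2-4\beta)-200\le-173 .
\end{gather*}
Since $2\cdot173\ge18^2$, the function $\Psi$ is concave, which proves the first claim.

For $e\in\{0,1\}$ we have $\beta(u)\le|u-e|$ and $|3u^2-2u^3-e|\le\frac32|u-e|$. Hence $|\Psi(u,v)-ve|\le107|u-e|$. Take $u=\PP(\zeta_i>\theta)$ and $e=\one_{\{\theta<z_i\}}$. Then \eqref{eq:G1} follows from the identities
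\[
\int_\R\bigl(\one_{\{\theta<z_i\}}-\one_{\{\theta<0\}}\bigr)d\theta=z_i,\qquad\int_\R\bigl|\PP(\zeta_i>\theta)-\one_{\{\theta<z_i\}}\bigr|\,d\theta=\E|\zeta_i-z_i| .
\]
Finally, $\Psi$ is quadratic in $v$, so the left-hand side of \eqref{eq:G2} equals $\sum_i\E\kappa_i^2\int\beta(\PP(\zeta_i>\theta))^2d\theta$. It remains to use $\beta(u)^2\le|u-e|$.
\end{proof}

\begin{lemma}
\label{lem:l1value}
The function
\[
W(x,y)=\sup\bigl\{\Gamma(f(s),y)-214S\,\ell(M,s)\ :\ (M,s)\text{ is a tree at }x\bigr\}
\]
is an $856S^2$-regular value function for $f$.
\end{lemma}
\begin{proof}
Let $t\in T$. By \eqref{eq:G1} and Lemma~\ref{lem:spread}, which does not use (A.2), the value of a tree is at most
\[
\ip{y}{f(t)}+107(3+\norm{x-t})-107S\,\ell(M,s).
\]
The tree with $m=0$ and $s=t$ has value $\ip{y}{f(t)}-214S\norm{x-t}^p$. Thus $W$ is finite and (P.2) holds. When $\norm{x-t}\le2$, the same two bounds show that a tree of value at least $W(x,y)-1$ has $\ell(M,s)\le14$. By Lemma~\ref{lem:spread}, such a tree satisfies $\E\norm{f(s)-f(t)}_1\le19S$.

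Joining trees as in Lemma~\ref{lem:join} mixes the laws of $f(s)$. By the joint concavity of $\Gamma$,
\[
\E W(x+\xi,y+\kappa)\le W(x,y)+214S\,\E\norm\xi^p .
\]
This gives (P.1) and one side of (P.3). For the other side, let $\dist(x,T)<2$ and take a tree $(M,s)$ of value $v\ge W(x,y)-1$. Use the tree $(M+h,s)$ at $(x+h,y+k)$, and average over the values $(h,k)$ of $(\xi,\kappa)$. By (A.1) and \eqref{eq:G2},
\[
\E W(x+\xi,y+\kappa)\ge v-214S^2\,\E\norm\xi^p-19S\,\E\norm\kappa_\infty^2 .
\]
Let $v$ tend to $W(x,y)$.
\end{proof}

\begin{theorem}
\label{thm:l1}
For every $(p,S)$-smooth Banach space $X$ and every $0<\alpha\le1$,
\[
e^\alpha(X,\ell_1^n)\le C\,S^2\,n^{\max\{\alpha/p-1/2,\,0\}} .
\]
\end{theorem}
\begin{proof}
Let $\rho(y)=\prod_i2\cos^2(\pi y_i)$ on $[-\frac12,\frac12]^n$. This density is log-concave, so its superlevel sets are convex. Under $\rho$, the variables $\partial_i\log\rho$ are independent, with mean zero and variance $4\pi^2$. Let $\norm k_\infty=1$. On each line parallel to $k$ the density is unimodal, and the line contributes the maximum of $\rho$ on it both to $\E[1/\tau_k]$ and to $\frac12\int|\partial_k\rho|$. Consequently,
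\[
\E[1/\tau_k]=\tfrac12\,\E|\partial_k\log\rho|\le\pi\norm k_2\le\pi\sqrt n .
\]
Apply Theorem~\ref{thm:scale} with this density and the value function of Lemma~\ref{lem:l1value}. Here $\lambda^{2\gamma}\le\pi n^\gamma$, and the claim follows from \eqref{eq:interp} and Lemma~\ref{lem:glue}.
\end{proof}

\begin{corollary}
For all $1\le u,v<\infty$ and $0<\alpha\le1$,
\[
e^\alpha(L_u,\ell_v^n)\le C(u,v)\,n^{\max\left\{\frac{\alpha}{\min\{u,2\}}-\frac{1}{\max\{v,2\}},\ 0\right\}} .
\]
The bound for $u=1$ holds with any metric space in place of $L_1$.
\end{corollary}
\begin{proof}
Use Proposition~\ref{prop:examples}, together with Theorem~\ref{thm:main} if $v>1$ and Theorem~\ref{thm:l1} if $v=1$.
\end{proof}

\section{Conclusions}

We associated with a partially defined map a network design problem, whose objective weighs conductances against dissipated power. Its optimal value is jointly smooth in the position of the root and in the injected current, and its averaged gradient gives extensions with loss $O(n^{1/p-1/q})$. This determines the order of $e(L_p,\ell_2^n)$ for $1\le p\le2$, as asked by Johnson and Lindenstrauss, and proves Kalton's conjecture.

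Two questions of Naor and Rabani \cite{NR} are not answered here. The first is whether the exponent $\alpha-1/2$ in Corollary~\ref{cor:Kalton} is optimal for $1/2<\alpha<1$. The second is whether uniform smoothness and convexity can be replaced by Markov type and metric Markov cotype. Our proof uses the linear structure of the domain both to translate networks and to lengthen increments, so the second question seems to need a further idea.

\end{document}
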